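\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}

\def\ve{\varepsilon}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cP{\mathcal P}


\begin{document}

\title{Digital predicates of the discrete logarithm are hard-core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the parity of the binary digit sum of $x$ is a hard-core predicate of $x\mapsto g^x$ in every group of prime order where discrete logarithms are hard to compute. The same holds for every fixed parity of digits, for thresholds and residues of polynomials of bounded degree in the digits, and for all predicates computed in a bounded number of passes with logarithmic memory. These predicates need not have any large Fourier coefficient, as the list decoding method requires. We show that a multiplicative derivative of any successful predictor has one. Modulo a product of two safe primes, the same conclusions follow from the hardness of factoring.
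\end{abstract}
\maketitle

\noindent
{\bf \S0. Introduction}

Let $g$ be an element of a finite group with $g^q=1$, $q\geq 2$, and draw the exponent $x$ uniformly from the integers in $[0,X)$, where $X\geq q$ (usually $X=q$). Define $n$ by $2^{n-1}<X\leq 2^n$ and assume $n\geq2$. Put $N=2^n$ and $\Omega=[0,N)\cap\Z$, and let $x_0,\ldots,x_{n-1}$ be the binary digits of $x$. For a function $P$ on $\Omega$ and a probabilistic algorithm $\cA$ with values $\pm1$, the \emph{advantage} of $\cA$ for $P$ is
$$
\big|\E[\cA(g^x)P(x)]-\E[\cA(g^x)]\,\E[P(x)]\big|.\eqno{(0.1)}
$$
If $P=\pm1$ and $\cA$ is right with probability $\ve$ above that of the better constant guess, then (0.1) is at least $2\ve$. One calls $P$ \emph{hard-core} if no polynomial time algorithm has advantage $n^{-O(1)}$. Such predicates convert a one-way function into pseudorandom bits. The problem of deciding which explicit predicates are hard-core for exponentiation goes back to Blum and Micali [B-M].

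A basic test case is given by the parities
$$
w_S(x)=(-1)^{\sum_{j\in S}x_j},\qquad S\subset\{0,\ldots,n-1\}.\eqno{(0.2)}
$$
By the theorem of Goldreich and Levin [G-L] they are hard to predict on average over $S$, but this says nothing about a given $S$. To our knowledge the question was open even for the parity of all the digits. We settle it for every $S$, and for a much larger class of predicates.

The \emph{width} of $A:\Omega\to\mathbb C$ is the largest rank, for $0\leq j\leq n$, of the matrix
$$
\big(A(y+2^jz)\big)_{0\leq y<2^j,\ 0\leq z<2^{n-j}}.
$$
Write $e(t)=e^{2\pi it}$. For $d\geq1$ let $\cP(d,W)$ be the class of functions
$$
f(x)=A(x)\,e\big(Q(x_0,\ldots,x_{n-1})\big),\eqno{(0.3)}
$$
where $|A|\leq1$, $A$ has width at most $W$, and $Q$ is a real polynomial of degree at most $d$. We say that $P$ is of \emph{type} $(d,W,L)$ if $P=\sum c_if_i$ with $f_i\in\cP(d,W)$ and $\sum|c_i|\leq L$. Throughout, $W,L\geq1$ and $0<\ve\leq 1$.

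\begin{thm}
Let $g$ have prime order $q$, and suppose that $\cA$ has advantage at least $\ve$ for some function of type $(d,W,L)$. Then, for every $s$, one can compute $s \bmod q$ from $g^s$ with probability at least $2/3$, using at most
$$
(nWL/\ve)^{C^d}\eqno{(0.4)}
$$
runs of $\cA$, group operations and bit operations. Here $C$ is an absolute constant.
\end{thm}

The reduction is uniform. It is given $g,q,n,d,W,L,\ve$ and needs no description of the predicate.

\begin{cor}
Fix $d$, and take $X=q$ in a family of groups of prime order where discrete logarithms cannot be computed in probabilistic polynomial time. The following predicates of the digits of $x$ are hard-core.
\begin{itemize}
\item[(a)] Every polynomial of degree at most $d$ over $\mathbb F_2$, in particular every $w_S$.
\item[(b)] Every condition `$Q\bmod m$ lies in a given interval', where $Q$ is an integer polynomial of degree at most $d$ and $\log m\leq n^{O(1)}$.
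\item[(c)] Every condition `$Q\geq0$', where $Q$ is a real polynomial of degree at most $d$, in particular the majority of the digits.
\item[(d)] Every predicate computed with $O(\log n)$ bits of memory in $O(1)$ passes over the digits, read in increasing or decreasing order.
\end{itemize}
Moreover the digit sum of $x$, or any $O(\log n)$ predicates from {\rm(a)} taken together, cannot be distinguished, given $g^x$, from the same quantity for an independent exponent.
\end{cor}

After [B-M], Long and Wigderson [L-W] and Peralta [Pe] treated $O(\log n)$ digits at one end of the exponent. Schnorr [Sc] reached almost all individual digits, and H{\aa}stad and N\"aslund [H-N] reached all of them, as well as blocks of $O(\log n)$ digits. The most general earlier result we know of is that of Akavia, Goldwasser and Safra [A-G-S]; see also [Mo-R] and the survey [G-L-S]. It applies to \emph{Fourier concentrated} predicates, which can be approximated in $L^2$ within $\ve$ by $(n/\ve)^{O(1)}$ characters of $\Z/q\Z$. Theorem 1 covers these too (see \S3). The parity of all the digits is at the opposite extreme: by Gelfond's estimate [Ge], its Fourier coefficients are all $O(q^{\log3/\log4-1})$. Simultaneous hardness of most of the digits is known under the stronger assumption that logarithms of short exponents are hard [P-S].

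Our reduction studies $F(x)=\cA(g^x)$ through the products $F(x+h)F(x)$, which can be evaluated from $g^x$ alone. We show that, after at most $d$ such differencings, a large nonzero Fourier coefficient appears. The main step is a decomposition of an arbitrary bounded function, made one digit at a time, into a short trigonometric sum and $n$ further pieces. In its low digits each piece has a Fourier expansion with small coefficients, but with polynomially bounded $\ell^1$-norm. The first property shows that the mean of $F(x+h)F(x)$ cannot account for the correlation of $F$ with the piece. The second turns the excess into a correlation with a function of lower degree.

Several ingredients have well-known relatives. The cancellation of the high digits under a small shift is the idea behind the work of Mauduit and Rivat [M-R] on digit sums of primes. Lowering the degree by Cauchy's inequality goes back to Weyl, and to [B-N-S] in complexity theory. Discarding light frequencies level by level recalls the algorithms of [G-L] and [K-M], and splitting at the first level where a threshold is crossed recalls [F-K].

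The order of $g$ need not be known, and this gives a statement based on factoring.

\begin{thm}
Let $M=(2q_1+1)(2q_2+1)$, where $q_1\neq q_2$ and all of $q_1,q_2,2q_1+1,2q_2+1$ are prime. Let $g$ be a square in $(\Z/M\Z)^*$, and put $q=q_1q_2$. Suppose that $\cA$ has advantage at least $\ve$ for some function of type $(d,W,L)$. Then, given $M,g,n,d,W,L,\ve$, one can factor $M$ with probability at least $2/3$ at the cost {\rm(0.4)}.
\end{thm}

For exponentiation modulo a Blum integer, H{\aa}stad, Schrift and Shamir [H-S-S] deduced from the hardness of factoring that each digit is hard-core, and that the digits in either half are simultaneously so. Theorem 2 allows predicates that depend on both halves.

We make no claim for the RSA and Rabin functions, where the shift $x\mapsto x+h$ is not available. The only substantial result used without proof is the algorithm of [A-G-S] for finding large Fourier coefficients, which is stated in \S3. The decomposition is proved in \S1 and the differencing is carried out in \S2.

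\bigskip
\noindent
{\bf 1. A decomposition along the binary digits}

Inner products and $L^p$-norms on a finite set are taken with respect to the uniform probability measure. Unless indicated otherwise, $\langle\cdot,\cdot\rangle$ refers to $\Omega$. Put
$$
D_H(\alpha)=\frac1H\sum_{0\leq y<H}e(\alpha y).
$$

\begin{lemma}
Let $I$ be a set of at most $H$ consecutive integers, let $1\leq R\leq\min(2H,N)$ be an integer, and let $\alpha$ be real. Then
$$
\sum_{a\bmod R}\Big|\frac1H\sum_{y\in I}e\Big(\Big(\alpha+\frac aR\Big)y\Big)\Big|\leq3n.\eqno{(1.1)}
$$
\end{lemma}

\begin{proof}
Each term is at most $\min\big(1,(2H\|\alpha+a/R\|)^{-1}\big)$, where $\|\cdot\|$ is the distance to $\Z$. The points $\alpha+a/R$ are $1/R$-spaced modulo 1, so the sum is at most
$$
2+\frac RH\sum_{1\leq i\leq R/2}\frac1i\leq4+2(n-1)\log2\leq3n.
$$
\end{proof}

For a $q$-periodic function $G$ on $\Z$ write
$$
\widehat G(a)=\frac1q\sum_{x\bmod q}G(x)e\Big(-\frac{ax}q\Big),\qquad G^0=G-\widehat G(0),\qquad\|G\|_*=\max_{a\not\equiv0}|\widehat G(a)|.
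$$
Since $q\leq N$, Lemma 1 gives for every real $\alpha$
$$
|\langle G^0,e(\alpha\,\cdot)\rangle|\leq3n\|G\|_*.\eqno{(1.2)}
$$

We next record some facts about width and type.

\begin{lemma}
The width of a product is at most the product of the widths. If $Q$ is linear in the digits, then $e(Q)$ has width $1$. The indicator of an initial or final segment of $\Omega$ has width at most $2$. Each predicate in {\rm(a)--(d)} of the Corollary, taken with values $\pm1$, is of type $(d,n^{O(1)},n^{O(1)})$.
\end{lemma}

\begin{proof}
Rank is submultiplicative under entrywise products, and a linear phase factors across every cut. If $t=t_1+2^jt_2$ with $0\leq t_1<2^j$, then
$$
1_{[y+2^jz<t]}=1_{[z<t_2]}+1_{[y<t_1]}1_{[z=t_2]},
$$
and there is a similar formula for final segments.

In (a), lift the polynomial to an integer polynomial $Q$. The predicate is $e(Q/2)$, of type $(d,1,1)$.

In (b), the indicator of an interval in $\Z/m\Z$ is $\sum_ac_ae(at/m)$ with $\sum|c_a|=O(\log2m)$, by the computation in Lemma 1. Substituting $t=Q$ gives type $(d,1,O(\log 2m))$.

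In (c), the predicate is a linear threshold function of $B\leq(n+1)^d$ monomials. Such a function can be realized with integer weights of size $2^{O(B\log 2B)}$ (see [Mu]). Thus (c) is a case of (b).

In (d), suppose that the machine has $2^\sigma$ states and makes $r$ passes. Control moves between the digits of $y$ and those of $z$ at most $2r$ times. Prescribe the states at these moments. The output, multiplied by the indicator that these states occur, is a function of $y$ times a function of $z$. Hence the width is at most $2^{2r\sigma}$.
\end{proof}

The following decomposition uses no structure of $f$.

\begin{lemma}
Let $f:\Omega\to\mathbb C$ satisfy $|f|\leq1$, and let $0<\tau\leq1$. Then
$$
f=u+\psi_1+\cdots+\psi_n,\qquad u(x)=\sum_{\xi\bmod N}c_\xi e\Big(\frac{\xi x}N\Big),\qquad\sum_\xi|c_\xi|\leq\frac1\tau.\eqno{(1.3)}
$$
For each $j$, with $H=2^j$, $0\leq y<H$ and $0\leq z<N/H$, one has
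$$
\psi_j(y+Hz)=\sum_{\xi\bmod H}e\Big(\frac{\xi y}H\Big)r_\xi(z),\qquad\|\psi_j\|_2\leq1,\qquad\max_\xi\|r_\xi\|_2\leq\tau,\eqno{(1.4)}
$$
and there are numbers $k_\xi(v)$ such that
$$
r_\xi(z)=\sum_{0\leq v<H}k_\xi(v)f(v+Hz),\qquad\sum_{\xi,v}|k_\xi(v)|\leq\frac{3n}{\tau^2}.\eqno{(1.5)}
$$
\end{lemma}

\begin{proof}
Put $f_0=f$ and $\Gamma_0=\{0\}$. Given $f_{j-1}$, expand it on each block of length $H=2^j$:
$$
f_{j-1}(y+Hz)=\sum_{\xi\bmod H}e\Big(\frac{\xi y}H\Big)\rho_\xi(z).
$$
Let $\Gamma_j=\{\xi:\|\rho_\xi\|_2>\tau\}$. Let $f_j$ be the sum of the terms with $\xi\in\Gamma_j$, and $\psi_j$ the sum of the others. By Parseval's identity
$$
\|f_j\|_2^2+\|\psi_j\|_2^2=\sum_\xi\|\rho_\xi\|_2^2=\|f_{j-1}\|_2^2\leq1.
$$
This gives (1.4), and also $|\Gamma_j|\leq\tau^{-2}$. With $u=f_n$, Cauchy's inequality gives (1.3).

It remains to prove (1.5). Regard the sets $\Gamma_i$ as fixed. Let $\Pi_i$ be the operator which, on each block $[2^iz,2^i(z+1))$, keeps the frequencies in $\Gamma_i$. Thus $\Pi_0$ is the identity and $f_i=\Pi_if_{i-1}$. For $i<j$ the operator $\Pi_i$ acts on every block $[Hz,H(z+1))$ as one and the same orthogonal projection of $L^2([0,H))$. On this space $T=\Pi_{j-1}\cdots\Pi_0$ is a contraction, and $T^*=T^*\Pi_{j-1}$. With $e_\xi(y)=e(\xi y/H)$ we have
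$$
\rho_\xi(z)=\big\langle Tf(\cdot+Hz),e_\xi\big\rangle_{[0,H)}=\frac1H\sum_{0\leq v<H}f(v+Hz)\,\overline{T^*e_\xi(v)}.
$$
So we may take $k_\xi=H^{-1}\overline{T^*e_\xi}$ for $\xi\notin\Gamma_j$, and $k_\xi=0$ otherwise. Then
$$
\sum_v|k_\xi(v)|\leq\|T^*e_\xi\|_2\leq\|\Pi_{j-1}e_\xi\|_2.
$$
On either half of $[0,H)$, the Fourier coefficient of $e_\xi$ at $\zeta\bmod H/2$ is $\pm D_{H/2}((\xi-2\zeta)/H)$. Therefore, by Lemma 1,
$$
\sum_{\xi\bmod H}\|\Pi_{j-1}e_\xi\|_2\leq\sum_{\zeta\in\Gamma_{j-1}}\ \sum_{\xi\bmod H}\Big|D_{H/2}\Big(\frac{\xi-2\zeta}H\Big)\Big|\leq3n|\Gamma_{j-1}|\leq\frac{3n}{\tau^2}.
$$
\end{proof}

\bigskip
\noindent
{\bf 2. Differencing}

In this section $F:\Z\to\mathbb C$ is $q$-periodic, $|F|\leq1$ and $q\leq N$. For $h\in\Z$ put
$$
\Delta_hF(x)=F(x+h)\overline{F(x)}.
$$
This function is again $q$-periodic and bounded by 1. Its mean over a period is
$$
\gamma(h)=\sum_{a\bmod q}|\widehat F(a)|^2e\Big(\frac{ah}q\Big).\eqno{(2.1)}
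$$
The first lemma shows that this mean may be subtracted when $F$ is tested against a piece of the form (1.4).

\begin{lemma}
Let $H=2^j$, let $\psi$ satisfy {\rm(1.4)} in place of $\psi_j$, and let $\eta\geq6n\tau$. Suppose that
$$
\E_z\big|\E_yF(y+Hz)\overline{\psi(y+Hz)}\big|^2\geq\eta^2.\eqno{(2.2)}
$$
For $|h|<H$ define
$$
\Psi_h(y+Hz)=1_{[0\leq y+h<H]}\,\psi(y+h+Hz)\,\overline{\psi(y+Hz)}.
$$
Then there are at least $\eta^2H/8$ integers $h$ with $|h|<H$ and
$$
|\langle(\Delta_hF)^0,\Psi_h\rangle|\geq\frac{\eta^2}4.\eqno{(2.3)}
$$
\end{lemma}

\begin{proof}
For any $\Phi:\Z\to\mathbb C$, let $\mathcal S(\Phi)$ be the left side of (2.2) with $\Phi$ in place of $F$. Expanding the square,
$$
\mathcal S(\Phi)=\frac1H\sum_{|h|<H}\langle\Delta_h\Phi,\Psi_h\rangle.\eqno{(2.4)}
$$
For $\Phi(x)=e(\alpha x)$ the derivative $\Delta_h\Phi$ is the constant $e(\alpha h)$. Also, by (1.4) and Lemma 1,
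$$
\mathcal S\big(e(\alpha\,\cdot)\big)^{1/2}=\Big\|\sum_{\xi\bmod H}D_H\Big(\alpha-\frac\xi H\Big)\overline{r_\xi}\Big\|_2\leq3n\tau\leq\frac\eta2.
$$
Combining this with (2.1) and (2.4),
$$
0\leq\frac1H\sum_{|h|<H}\langle\gamma(h),\Psi_h\rangle=\sum_{a\bmod q}|\widehat F(a)|^2\,\mathcal S\big(e(a\cdot/q)\big)\leq\frac{\eta^2}4.
$$
Subtracting from (2.4) with $\Phi=F$, we obtain
$$
\frac1H\sum_{|h|<H}|\langle(\Delta_hF)^0,\Psi_h\rangle|\geq\frac{3\eta^2}4.
$$
The values of $h$ that fail (2.3) contribute at most $\eta^2/2$ to the left side. Every inner product is at most $2\|\Psi_h\|_1\leq2\|\psi\|_2^2\leq2$ in absolute value, and the count follows.
\end{proof}

By a \emph{random shift} we mean an integer $h$ obtained by choosing $j$ uniformly in $\{1,\ldots,n\}$ and then $h$ uniformly with $|h|<2^j$. We extend (0.3) by letting $\cP(0,W)$ be the set of characters $e(\alpha x)$, $\alpha\in\mathbb R$.

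\begin{lemma}
Let $d\geq1$, $W\geq2$ and $K\geq nW/\ve$. Suppose that $|\langle F^0,f\rangle|\geq\ve$ for some $f\in\cP(d,W)$. Then either $\|F\|_*\geq K^{-6}$, or, with probability at least $K^{-7}$ over a random shift $h$, there is $f'\in\cP(d-1,W^2)$ with
$$
|\langle(\Delta_hF)^0,f'\rangle|\geq K^{-26}.\eqno{(2.5)}
$$
\end{lemma}

\begin{proof}
Note that $K\geq2n\geq4$. Put
$$
\eta=\frac1{4K},\qquad\tau=\frac\eta{6n}\geq K^{-4},
$$
and decompose $f$ by Lemma 3. If $|\langle F^0,u\rangle|\geq\ve/2$, then (1.2) and (1.3) give
$$
\|F\|_*\geq\frac{\ve\tau}{6n}\geq\frac\tau{3K}\geq K^{-6}.
$$
Otherwise $|\langle F^0,\psi_j\rangle|\geq\ve/(2n)$ for some $j$. Fix this $j$ and put $H=2^j$. The mean of $\psi_j$ is that of $r_0$, so it is at most $\tau\leq\ve/(4n)$ in absolute value. Hence
$$
|\langle F,\psi_j\rangle|\geq\frac\ve{4n}\geq W\eta.\eqno{(2.6)}
$$
In each of the two cases below we apply Lemma 4 at this scale $H$. A random shift then satisfies $|h|<H$ and (2.3) with probability at least $\eta^2/(16n)\geq K^{-7}$. So it suffices to deduce (2.5) from (2.3).

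Consider first $d\geq2$. By (2.6) and Cauchy's inequality, $\psi=\psi_j$ satisfies (2.2). By (1.4) and (1.5), $\Psi_h$ is a linear combination of the functions
$$
f'(y+Hz)=1_{[0\leq y+h<H]}\,e\Big(\frac{(\xi-\xi')y}H\Big)f(v+Hz)\overline{f(v'+Hz)}.\eqno{(2.7)}
$$
The coefficients are $e(\xi h/H)k_\xi(v)\overline{k_{\xi'}(v')}$, and their absolute values sum to at most $9n^2\tau^{-4}$. Thus (2.3) implies that one of these functions satisfies
$$
|\langle(\Delta_hF)^0,f'\rangle|\geq\frac{\eta^2\tau^4}{36n^2}=\tau^6\geq K^{-26}.
$$

We check that $f'\in\cP(d-1,W^2)$. Write $f=Ae(Q)$. In $Q(v+Hz)-Q(v'+Hz)$ the monomials involving only digits of $z$ cancel, and the others have degree at most $d-1$ in those digits. The phase $(\xi-\xi')y/H$ is linear in the digits. The remaining factor is
$$
1_{[0\leq y+h<H]}\cdot A(v+Hz)\overline{A(v'+Hz)},
$$
a function of $y$ times a function of $z$. At a cut in position $i\leq j$ its rank is at most 2, since the first factor is the indicator of an initial or final segment of $[0,H)$. At a cut in position $i>j$ its rank is at most $W^2$, since the matrix of $z\mapsto A(v+Hz)$ is a submatrix of the matrix of $A$.

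Now let $d=1$. Then $f$ itself has width at most $W$, so the functions $z\mapsto f(v+Hz)$, $0\leq v<H$, span a space of dimension at most $W$. By (1.5) this space contains every $r_\xi$. Choose an orthonormal basis $(b_i)$ of it and write $r_\xi=\sum_ir_{\xi,i}b_i$. Then
$$
\psi_j(y+Hz)=\sum_i\phi_i(y)b_i(z),\qquad\phi_i(y)=\sum_{\xi\bmod H}r_{\xi,i}\,e\Big(\frac{\xi y}H\Big).
$$
Since $|r_{\xi,i}|\leq\|r_\xi\|_2$, it follows from (1.4) and (1.5) that
$$
\|\phi_i\|_2\leq1,\qquad\max_\xi|r_{\xi,i}|\leq\tau,\qquad\sum_\xi|r_{\xi,i}|\leq\frac{3n}{\tau^2}.\eqno{(2.8)}
$$
By (2.6) there is an $i$ with $|\langle F,\phi_ib_i\rangle|\geq\eta$. Cauchy's inequality in $z$ shows that $\psi(y+Hz)=\phi_i(y)$ satisfies (2.2). It also satisfies (1.4), with the constants $r_{\xi,i}$ as coefficients.

For this $\psi$ the function $\Psi_h$ depends only on $x\bmod H$. By Lemma 1, the Fourier coefficients on $\Z/H\Z$ of $1_{[0\leq y+h<H]}$ have $\ell^1$-norm at most $3n$. With (2.8), those of $\Psi_h$ have $\ell^1$-norm at most $3n\cdot9n^2\tau^{-4}$. So (2.3) gives a character $f'$ with
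$$
|\langle(\Delta_hF)^0,f'\rangle|\geq\frac{\tau^6}{3n}\geq K^{-26}.
$$
\end{proof}

Iteration gives the statement needed for the reductions.

\begin{prop}
Let $d\geq0$, $W\geq2$, $K\geq nW/\ve$ and $\delta=K^{-30^{d+1}}$. Suppose that $|\langle F^0,f\rangle|\geq\ve$ for some $f\in\cP(d,W)$. If $h_1,\ldots,h_d$ are independent random shifts, then
$$
\sum_{k=0}^d\mathbb P\big[\|\Delta_{h_k}\cdots\Delta_{h_1}F\|_*\geq\delta\big]\geq\delta.\eqno{(2.9)}
$$
\end{prop}

\begin{proof}
We use induction on $d$. If $d=0$, then (1.2) gives $\|F\|_*\geq\ve/(3n)\geq K^{-2}$, so the term $k=0$ equals 1.

For $d\geq1$ apply Lemma 5. In its first alternative the term $k=0$ again equals 1. In the second, with probability at least $K^{-7}$ the function $\Delta_{h_1}F$ satisfies our hypothesis with $d-1,W^2,K^{-26},K^{28}$ in place of $d,W,\ve,K$; here we use $nW^2\leq K^2$. The induction hypothesis applies to it with $\delta'=K^{-28\cdot30^d}\geq\delta$. The left side of (2.9) is therefore at least $K^{-7}\delta'\geq\delta$.
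\end{proof}

Some restriction on $f$ is necessary. If $q$ is an odd prime and $F=f$ is the Legendre symbol, then Weil's bound gives $\|\Delta_{h_k}\cdots\Delta_{h_1}F\|_*=O(2^kq^{-1/2})$ for all shifts.

\bigskip
\noindent
{\bf 3. The reductions and conclusion}

We use the following theorem of Akavia, Goldwasser and Safra ([A-G-S], Theorem 5; see also [G-L-S], \S3).

\medskip
\noindent
{\it There is a probabilistic algorithm which, given $R$, $0<\theta<1$ and query access to a function $G:\Z/R\Z\to\mathbb C$ with $|G|\leq1$, runs in time polynomial in $\log R$ and $1/\theta$ and outputs at most $2/\theta^2$ residues. With probability at least $9/10$, these include every frequency at which the Fourier coefficient of $G$ exceeds $\theta$ in absolute value.}
\medskip

The first step is common to both theorems. Let $\cA$ have advantage at least $\ve$ for a function $P$ of type $(d,W,L)$. Let $m$ be the mean of $P$ on $[0,X)$. Since $|P|\leq L$, the function $P-m$ is of type $(d,W,2L)$.

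Write $\cA_\omega$ for $\cA$ run with the coins $\omega$, and put $F_\omega(x)=\cA_\omega(g^x)$. This function is $q$-periodic. The quantity
$$
\E_{x<X}F_\omega(x)\big(P(x)-m\big)=\E_{x<X}F_\omega^0(x)\big(P(x)-m\big)\eqno{(3.1)}
$$
is bounded by $2L$, and its average over $\omega$ has absolute value at least $\ve$. Hence (3.1) has absolute value at least $\ve/2$ with probability at least $\ve/(4L)$.

Recall that $X>N/2$. Multiplication by $1_{[0,X)}$ at most doubles the width, and our classes are closed under complex conjugation. For each such $\omega$ there is therefore an $f\in\cP(d,2W)$ with
$$
|\langle F_\omega^0,f\rangle|\geq\frac\ve{8L}.
$$
We apply the Proposition with
$$
K=\frac{16nWL}\ve,\qquad\delta=K^{-30^{d+1}}.
$$
Choose $\omega$ at random, $k$ uniformly in $\{0,\ldots,d\}$, and independent random shifts $h_1,\ldots,h_k$. For a power $t$ of $g$ define
$$
\mathcal B(t)=\prod_{J\subset\{1,\ldots,k\}}\cA_\omega\Big(t\,g^{\sum_{i\in J}h_i}\Big),\qquad G(x)=\mathcal B(g^x).
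$$
Each value of $\mathcal B$ costs at most $2^d$ runs of $\cA$. Since $F_\omega$ is real, $G=\Delta_{h_k}\cdots\Delta_{h_1}F_\omega$. By (2.9), with probability at least
$$
\frac\ve{4L}\cdot\frac\delta{d+1}\geq\delta^2
$$
there is an integer $a$ such that
$$
0<a<q,\qquad|\widehat G(a)|\geq\delta.\eqno{(3.2)}
$$

For each theorem we now describe a procedure which costs $\delta^{-O(1)}$, checks its own answer, and succeeds with probability at least $4/5$ when (3.2) holds. Repeating the whole experiment $\lceil2\delta^{-2}\rceil$ times raises the probability of success above $2/3$. The total cost is $\delta^{-O(1)}$, which is of the form (0.4).

Suppose that $g$ has prime order $q$ and that $t=g^s$ is given. We may assume $t\neq1$. We have query access both to $G$ and to
$$
G_s(x)=\mathcal B(t^x)=G(sx),
$$
and $\widehat{G_s}(sa)=\widehat G(a)$. As in [A-G-S], run the algorithm above on both functions, with $R=q$ and $\theta=\delta/2$. With probability at least $4/5$ the first list contains $a$ and the second contains $sa$. For each nonzero $a'$ in the first list and each $b'$ in the second, test whether $g^{b'/a'}=t$, the quotient being taken modulo $q$. This finds $s$ and proves Theorem 1.

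\medskip

Parts (a)--(d) of the Corollary follow from Theorem 1 and Lemma 2. For its last assertion, let $V$ be a function on $\Omega$ with $r$ values and let $x'$ be an independent copy of $x$. For any test $\mathcal D$ with values $\pm1$,
$$
\E\,\mathcal D\big(g^x,V(x)\big)-\E\,\mathcal D\big(g^x,V(x')\big)=\sum_v\operatorname{Cov}\big(\mathcal D(g^x,v),1_{[V(x)=v]}\big).\eqno{(3.3)}
$$
If (3.3) has absolute value at least $\ve$, then for some $v$ the algorithm $\mathcal D(\cdot,v)$ has advantage at least $\ve/r$ for $1_{[V=v]}$. In our cases $r=n^{O(1)}$, so the reduction can try every $v$. If $V$ is the digit sum, the indicator has width at most $n+1$. If $V$ is a tuple of polynomials of degree at most $d$ over $\mathbb F_2$, the indicator is an average of functions $\pm(-1)^Q$ with $\deg Q\leq d$, and so is of type $(d,1,1)$. Theorem 1 applies in both cases.

Two variants follow at once. First, if $\E_{x<X}|P-P'|\leq\ve/4$, then advantage $\ve$ for $P$ gives advantage at least $\ve/2$ for $P'$. Since $e(ax/q)\in\cP(1,1)$, this covers the Fourier concentrated predicates.

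Second, let $g$ be a primitive root modulo a safe prime $2q+1$, with $q$ odd, and let $x$ be uniform in $[0,2q)$. The digit $x_0$ is then easy to compute. On either class $x=2x'+x_0$, the function $x'\mapsto P(2x'+x_0)$ has the same type as $P$, and $g^x=g^{x_0}(g^2)^{x'}$. By Theorem 1 for $g^2$, our predicates are hard-core conditionally on $x_0$.

\medskip

We turn to Theorem 2, where $q$ is unknown. We can still evaluate $G$ at any integer, and we recover a divisor of $q$ by the continued fraction step of Shor's algorithm [Sh]. Let $R$ be the least power of 2 with $R\geq8N^2/\delta$, and regard the restriction of $G$ to $[0,R)$ as a function on $\Z/R\Z$.

Assume (3.2), and let $b$ be an integer nearest to $Ra/q$. Then $0<b<R$ and
$$
\Big|\frac aq-\frac bR\Big|\leq\frac1{2R}<\frac1{2q^2}.\eqno{(3.4)}
$$
The Fourier coefficient at $b$ equals
$$
\frac1R\sum_{0\leq x<R}G(x)e\Big(-\frac{bx}R\Big)=\sum_{a'\bmod q}\widehat G(a')D_R\Big(\frac{a'}q-\frac bR\Big).\eqno{(3.5)}
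$$
By (3.4), the term $a'=a$ has absolute value at least $2\delta/\pi$. For $a'\neq a$ we have $\|a'/q-b/R\|\geq1/(2q)$, so each of the other terms is at most $q/R$. Thus (3.5) has absolute value at least
$$
\frac{2\delta}\pi-\frac{q^2}R\geq\frac{2\delta}\pi-\frac\delta8>\frac\delta2.
$$
The algorithm of [A-G-S] with $\theta=\delta/2$ therefore lists $b$ with probability at least $9/10$.

By (3.4) and Legendre's criterion, $a/q$ in lowest terms is a convergent of $b/R$. Its denominator is $q_1$, $q_2$ or $q_1q_2$. For every listed frequency $b'$ and every denominator $\ell$ of a convergent of $b'/R$, test whether $2\ell+1$ is a proper divisor of $M$, and whether
$$
Z^2-(M+1-4\ell)Z+M
$$
has an integer root that is a proper divisor of $M$. The first test succeeds if $\ell=q_1$ or $\ell=q_2$. The second succeeds if $\ell=q_1q_2$, since the roots are then $2q_1+1$ and $2q_2+1$. As $M<9q\leq9N$, all this arithmetic is within the stated cost. This proves Theorem 2.

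\begin{thebibliography}{A-G-S}

\bibitem[A-G-S]{AGS} A.~Akavia, S.~Goldwasser, S.~Safra, \emph{Proving hard-core predicates using list decoding}, Proc. 44th FOCS (2003).

\bibitem[B-N-S]{BNS} L.~Babai, N.~Nisan, M.~Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. 45 (1992).

\bibitem[B-M]{BM} M.~Blum, S.~Micali, \emph{How to generate cryptographically strong sequences of pseudo-random bits}, SIAM J. Comput. 13 (1984).

\bibitem[F-K]{FK} M.~Forbes, Z.~Kelley, \emph{Pseudorandom generators for read-once branching programs, in any order}, Proc. 59th FOCS (2018).

\bibitem[G-L-S]{GLS} S.~Galbraith, J.~Laity, B.~Shani, \emph{Finding significant Fourier coefficients: clarifications, simplifications, applications and limitations}, arXiv:1607.01842.

\bibitem[Ge]{Ge} A.~O.~Gelfond, \emph{Sur les nombres qui ont des propri\'et\'es additives et multiplicatives donn\'ees}, Acta Arith. 13 (1968).

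\bibitem[G-L]{GL} O.~Goldreich, L.~Levin, \emph{A hard-core predicate for all one-way functions}, Proc. 21st STOC (1989).

\bibitem[H-N]{HN} J.~H{\aa}stad, M.~N\"aslund, \emph{The security of all RSA and discrete log bits}, J. ACM 51 (2004).

\bibitem[H-S-S]{HSS} J.~H{\aa}stad, A.~Schrift, A.~Shamir, \emph{The discrete logarithm modulo a composite hides $O(n)$ bits}, J. Comput. System Sci. 47 (1993).

\bibitem[K-M]{KM} E.~Kushilevitz, Y.~Mansour, \emph{Learning decision trees using the Fourier spectrum}, SIAM J. Comput. 22 (1993).

\bibitem[L-W]{LW} D.~Long, A.~Wigderson, \emph{The discrete logarithm hides $O(\log n)$ bits}, SIAM J. Comput. 17 (1988).

\bibitem[M-R]{MR} C.~Mauduit, J.~Rivat, \emph{Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers}, Ann. of Math. 171 (2010).

\bibitem[Mo-R]{MoR} P.~Morillo, C.~R\`afols, \emph{The security of all bits using list decoding}, Proc. PKC 2009.

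\bibitem[Mu]{Mu} S.~Muroga, \emph{Threshold logic and its applications}, Wiley, 1971.

\bibitem[P-S]{PS} S.~Patel, G.~Sundaram, \emph{An efficient discrete log pseudo random generator}, Proc. CRYPTO 1998.

\bibitem[Pe]{Pe} R.~Peralta, \emph{Simultaneous security of bits in the discrete log}, Proc. EUROCRYPT 1985.

\bibitem[Sc]{Sc} C.~P.~Schnorr, \emph{Security of almost all discrete log bits}, ECCC Report TR98-033 (1998).

\bibitem[Sh]{Sh} P.~Shor, \emph{Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer}, SIAM J. Comput. 26 (1997).

\end{thebibliography}

\end{document}
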